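\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,latexsym}

\title{Constant mean curvature tubes of every small radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
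\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\frakJ}{{\mathfrak J}}
\newcommand{\frakN}{{\mathfrak N}}
\newcommand{\len}{{\mathsf l}}
\newcommand{\hh}{{\mathsf h}}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill $\Box$\medskip}

\begin{document}
\maketitle

\begin{abstract}
Mazzeo and Pacard showed that the tube of radius $\rho$ about a nondegenerate closed geodesic can be perturbed to have constant mean curvature, provided $\rho$ avoids a sequence of resonant intervals. We prove that this is possible for every small $\rho$, and that nondegeneracy can be replaced by a homological condition. Hence every closed Riemannian manifold of dimension at least three contains immersed tubes of every sufficiently large constant mean curvature. For minimal submanifolds of any dimension greater than one, we show by example that the estimates obtained for nondegenerate geodesics cannot hold at all radii.
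\end{abstract}

\section{Introduction}

Hypersurfaces of large constant mean curvature (CMC) in a smooth closed Riemannian manifold $(M^{n+1},g)$, $n\geq 2$, can often be found by perturbing the boundary of a thin neighbourhood of a submanifold. For a point this goes back to Ye \cite{Ye}, who worked near a nondegenerate critical point of the scalar curvature. Pacard and Xu \cite{PX} dispensed with nondegeneracy, and found CMC spheres of every large mean curvature in every $(M,g)$. For submanifolds of positive dimension, the general results known so far assume nondegeneracy, and they also leave out infinitely many intervals of values of the mean curvature. Our purpose is to remove both restrictions for curves.

Let $\Gamma^\ell$ be a closed immersed submanifold, $1\leq \ell\leq n-1$. Let $\Phi$ be a normal field, and let $w$ be a function on the unit normal bundle $SN\Gamma$ which is orthogonal to the linear functions on each fibre. Following \cite{MP}, we write $\calT_\rho(w,\Phi)$ for the hypersurface
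\[
SN\Gamma\ni(y,\theta)\longmapsto \exp_y\big(\Phi(y)+\rho\,(1+w(y,\theta))\,\theta\big).
\]
The mean curvature $H$ is the average of the principal curvatures, and the problem is to solve
\begin{equation}
H\big(\calT_\rho(w,\Phi)\big)=\frac{n-\ell}{n\rho}
\label{eq:cmc}
\end{equation}
with $w$ and $\Phi$ small.

Mazzeo and Pacard \cite{MP} did this for a simple nondegenerate closed geodesic of length $\Lambda$. They omit an interval of length $\calO(j^{-9/4})$ about each radius $\sqrt{n-1}\,\Lambda/(2\pi j)$, where the linearized equation degenerates. Mahmoudi, Mazzeo and Pacard \cite{MMP} treated nondegenerate minimal submanifolds of any dimension, and reduced the measure of the omitted part of $(0,\rho)$ to $\calO(\rho^N)$ for every $N$. Related hypersurfaces of Delaunay type were constructed by Ma \cite{Ma}, along nondegenerate geodesics in three-manifolds and for a sequence of mean curvatures, and by Bettiol and Piccione \cite{BP} in manifolds of cohomogeneity one. Our first result is that for geodesics nothing need be omitted.

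\begin{theorem}\label{th:1}
Let $\Gamma$ be a closed geodesic with nondegenerate Jacobi operator. There is $\rho_0>0$ such that (\ref{eq:cmc}) has a solution $(w_\rho,\Phi_\rho)$ for every $\rho\in(0,\rho_0)$, and
\begin{equation}
\|w_\rho\|_{\calC^k}+\|\Phi_\rho\|_{\calC^k}=\calO(\rho^2)\quad\mbox{as }\rho\to0,\quad\mbox{for every }k.
\label{eq:reg}
\end{equation}
The hypersurfaces are embedded if $\Gamma$ is simple.
\end{theorem}

The norms in (\ref{eq:reg}) are the ordinary ones, with no rescaling along $\Gamma$.

We turn to degenerate geodesics. Call $\Lambda>0$ a {\it min-max length} if, for some nonzero homology class of the free loop space relative to the constant loops, $\Lambda^2$ is the infimum of the numbers $b$ such that the class is represented by loops $c:\R/\Z\to M$ with $\int|c'|^2<b$.

\begin{theorem}\label{th:2}
Suppose that either
\begin{itemize}
\item[(i)] $\Lambda$ is a min-max length, or
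\item[(ii)] $\Lambda$ is the length of an isolated closed geodesic $\Gamma$ whose local homology, in the sense of Gromoll and Meyer \cite{GM}, is nonzero.
\end{itemize}
Then for every small $\rho>0$ there is a closed curve $\gamma_\rho$ about which (\ref{eq:cmc}) has a solution. Here $\|\Phi\|_{\calC^2}=\calO(\rho^2)$, and $w=\calO(\rho)$ in $\calC^2$ once arclength is rescaled by $1/\rho$. As $\rho\to0$, the curves $\gamma_\rho$ approach smoothly the set of closed geodesics of length $\Lambda$, and in case (ii) they converge to $\Gamma$.
\end{theorem}

In case (i) nothing is assumed about the set of closed geodesics, so we obtain a statement valid for all metrics.

\begin{corollary}\label{co:1}
Every closed connected Riemannian manifold $M^{n+1}$, $n\geq2$, contains, for every sufficiently large $H$, an immersed $S^{n-1}$-bundle over the circle with constant mean curvature $H$. It can be taken embedded if $M$ is not simply connected.
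\end{corollary}

In an orientable three-manifold these surfaces are tori. For comparison, the min-max theorem of Gaia and Li \cite{GL} gives there, for almost every $H>0$, a branched CMC surface with an upper bound on its genus.

One would like to extend Theorem~\ref{th:1} to all the minimal submanifolds considered in \cite{MMP}. That extension is false.

\begin{theorem}\label{th:3}
Let $2\leq\ell\leq n-1$. There are a smooth metric on $S^\ell\times S^{n+1-\ell}$, a nondegenerate totally geodesic sphere $\Gamma^\ell$, and a sequence $\rho_j\to0$, along no subsequence of which does (\ref{eq:cmc}) have solutions satisfying (\ref{eq:reg}).
\end{theorem}

These results have two limitations. We do not claim that the hypersurfaces of Theorem~\ref{th:1} are disjoint, or vary continuously, as $\rho$ crosses a resonance; the discussion in \cite[\S5]{MP} indicates that they will not in general form a single foliation. Also, Theorem~\ref{th:3} concerns solutions satisfying (\ref{eq:reg}). We do not know whether the missing radii can be reached, when $\ell\geq2$, by rapidly oscillating perturbations of the tube.

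The parametrization of the tubes and the splitting into spherical harmonics are taken from \cite{MP}. At a resonance we retain the amplitude $a\in\C$ of the resonant mode as an unknown. The equation for $a$ turns out to be rotationally symmetric to infinite order in $\rho$. Its leading nonlinear term is $q|a|^2a$, where
\begin{equation}
q=\frac{(n-1)(n^2-10n+10)}{12}.
\label{eq:q}
\end{equation}
This is nonzero for every integer $n\geq2$, and a winding number argument gives a solution. The sign of $q$ is the direction in which Euclidean unduloids branch from the cylinder, which is known to depend on the dimension \cite{MM}, \cite{KM}. For Theorem~\ref{th:2} we combine this with a finite dimensional variational reduction, in the spirit of \cite{PX}. When $\ell\geq2$ the amplitude equation can have a quadratic term, and this is the source of Theorem~\ref{th:3}.

\section{Geometry of rippled tubes}

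In \S\S2--5 we have $\ell=1$, and we set $d=n-1$. So that one construction will serve for both existence theorems, we allow curves which are only nearly geodesic.

\subsection{Admissible curves}

Let $\gamma$ be a smooth closed curve of length $L$, with arclength $t$ and curvature vector $\kappa$. We work with the metric pulled back to a neighbourhood of the zero section of $N\gamma$, so self-intersections play no role. A normal frame which is parallel for the normal connection gives local Fermi coordinates $(t,x)$, in which
\begin{equation}
g=(1-2\langle\kappa,x\rangle)\,dt^2+|dx|^2+\calO(|x|^2).
\label{eq:fermi}
\end{equation}
Primes denote derivatives in $t$, and dots denote derivatives in $s=t/\rho$. Set
\[
\frakJ\Phi=\Phi''+\mathrm{Rm}(\Phi,\gamma')\gamma',\qquad \calL=\del_s^2+\Delta_\theta+d.
\]
Let $\Pi_0$, $\hat\Pi$, $\tilde\Pi$ be the fibrewise projections onto spherical harmonics of degree $0$, degree $1$, and degree at least $2$. We identify a normal field $Y$ with the function $\langle Y,\theta\rangle$.

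We write $\|\cdot\|_k$ for the $\calC^{k,1/2}$ norm in the variables $(s,\theta)$, and $\|\cdot\|_\infty$ for the supremum norm. The norms $\|\cdot\|_{\calC^k}$ always refer to $(t,\theta)$. For normal fields and $k\geq2$ we also use
\[
|\Psi|_k=\|\Psi\|_{\calC^1}+\|\Psi''\|_{k-2}.
\]
A quantity is $\calO(\rho^\infty)$ if it is $\calO(\rho^N)$ for all $N$.

\begin{definition}
Consider a family of data $(\rho,\gamma,j,\calV,S)$, where $j$ is an integer, $\calV$ is a finite dimensional space of smooth normal fields, and $S$ is a set of a fixed number (possibly zero) of equally spaced points of $\gamma$. The family is admissible if the following hold uniformly.
\begin{itemize}
\item[(A1)] $L$ and $1/L$ are bounded, and $\kappa/\rho$ is bounded in every $\calC^k$.
\item[(A2)] $|\sqrt d\,L/(2\pi\rho)-j|\leq2/3$.
\item[(A3)] $\kappa\in\calV$. For each continuous normal field $Y$ there is a unique pair $(\Psi,p)$ with
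\[
\frakJ\Psi=Y+p,\qquad \Psi|_S=0,\qquad p\in\calV,
\]
and $\|\Psi\|_{\calC^2}+\|p\|_{\calC^k}\leq c_k\|Y\|_\infty$ for every $k$.
\end{itemize}
\end{definition}

A nondegenerate geodesic is admissible for all small $\rho$, with $\calV=0$, $S=\emptyset$ and a suitable $j$. All estimates in \S\S2--4 are uniform over an admissible family. We put
\[
\omega=\frac{2\pi j\rho}{L},\qquad \lambda=d-\omega^2=\calO(\rho),\qquad U=\re\,(a\,e^{i\omega s}),
\]
where $a\in\C$ ranges over a fixed disc. Thus $\calL U=\lambda U$.

\subsection{Expansion of the mean curvature}

Write $\calH=n\rho\,H(\calT_\rho(w,\Phi))-d$, so that (\ref{eq:cmc}) reads $\calH=0$. Define
\[
Q(u,v)=d\,uv-\frac d2\,\dot u\dot v,\qquad C(u)=-d\,u^3+\frac d2\,u\dot u^2+\frac32\,\dot u^2\ddot u.
\]

\begin{proposition}\label{pr:H}
Let $V=\Pi_0V$, $W=\tilde\Pi W$, and
\begin{equation}
w=\rho\,U+\rho^2(V+W),\qquad \Phi=\rho^2\Psi.
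\label{eq:ansatz}
\end{equation}
Then
\begin{equation}
\begin{split}
\calH={}&-\rho\lambda U-\rho\langle\kappa,\theta\rangle+\rho^2\big(-\calL V-\calL W+Q(U,U)+f_2\big)\\
&+\rho^3\big(2Q(U,V)+C(U)+BU+f_3+E(U,W)\big)\\
&-\rho^3\langle\frakJ\Psi-c_0\dot U\Psi',\theta\rangle+\rho^4\calR.
\end{split}
\label{eq:H}
\end{equation}
Here $c_0$ is a constant, $f_2(t,\theta)$ is even in $\theta$, and $f_3(t,\theta)$ is odd. The expression $BU$ is linear in $U,\dot U,\ddot U$, with coefficients depending on $(t,\theta)$. The expression $E=\tilde\Pi E$ is bilinear in the $2$-jets of $U$ and $W$ with respect to $(s,\theta)$. Finally, $\calR$ is a function of $t$, $\theta$, the $2$-jets of $U,V,W$, and $\Psi,\Psi',\Psi''$. All these functions are smooth, with derivatives bounded independently of $\rho$ on bounded sets.
\end{proposition}

\begin{proof}
Dilate the Fermi coordinates by $1/\rho$ about the point $(t,\Phi(t))$. This shows that $\calH$ is a universal smooth function of $\theta$, the $2$-jet of $w$ in $(s,\theta)$, $\Phi'$, $\rho\Phi''$, and the values of $g$ and $\rho\,\del g$ at $(t,\Phi+\rho(1+w)\theta)$. It is therefore smooth in $\rho$ and in the jets of $w$ and $\Phi$, up to $\rho=0$.

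In its Taylor expansion, give $\rho$ and $w_0=\Pi_0w$ weight $1$, and give $\tilde w=\tilde\Pi w$ and $\Phi$ weight $2$. By (A1), a factor $\kappa$ in a coefficient adds $1$ to the weight. Terms of weight at least $4$ go into $\rho^4\calR$. The others are of five kinds.

{\it Powers of $\rho$.} When $w$ and $\Phi$ vanish, $\calH$ is the value of $x\cdot\del_x\log\sqrt{\det g}$ at $x=\rho\theta$. This gives $-\rho\langle\kappa,\theta\rangle+\rho^2f_2+\rho^3f_3$, with the stated parities.

{\it Terms in $w$ alone.} These are the terms for a graph over the Euclidean cylinder. The linear part is $-\calL w$. When $w=w_0$ the exact expression is
\[
\frac{d}{(1+w_0)(1+\dot w_0^2)^{1/2}}-\frac{\ddot w_0}{(1+\dot w_0^2)^{3/2}}-d=-\calL w_0+Q(w_0,w_0)+C(w_0)+\cdots.
\]
The term bilinear in $w_0$ and $\tilde w$ gives $E$. It lies in the range of $\tilde\Pi$ by $O(n)$-equivariance.

{\it Terms in $\rho$ and $w$.} By (\ref{eq:fermi}), those with a single factor $\rho$ also carry a factor $\kappa$. Hence only terms linear in $w_0$ have weight at most $3$, and they give $\rho^3BU$.

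{\it Terms linear in $\Phi$ and free of $w$.} Let $\gamma_\e=\exp_\gamma(\e\Phi)$. By the first variation of distance, the point $(t,\e\Phi+\rho\theta)$ is at distance $\rho+\calO(\e^2)$ from $\gamma_\e$. So $\calT_\rho(0,\e\Phi)$ agrees to first order in $\e$ with the geodesic tube about $\gamma_\e$. The curvature vector of $\gamma_\e$ has derivative $\frakJ\Phi$ at $\e=0$, up to terms with a factor $\kappa$. By the first case, the contribution is $-\rho\langle\frakJ\Phi,\theta\rangle$, up to terms with a factor $\rho\kappa$ or $\rho^2$.

{\it Terms bilinear in $w_0$ and $\Phi$ and free of $\rho$.} The derivative $\Phi''$ does not occur, and $\Phi$ itself occurs only with a factor $\kappa$. The terms with $\Phi'$ are Euclidean. By $O(n)$-equivariance and the symmetry $s\mapsto-s$, they reduce to a multiple of $\dot w_0\langle\Phi',\theta\rangle$.
\end{proof}

\section{Linear operators}

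We need inverses for the linear operators in (\ref{eq:H}). The terms $Q(U,V)$ and $\dot U\Psi'$ are not small enough to be absorbed directly, and we handle them using the oscillation of $U$.

\subsection{Green operators}

On the range of $\tilde\Pi$ we have $\Delta_\theta+d\leq-(n+1)$. Hence $\calL$ has an inverse $\tilde G$ there whose kernel decays exponentially in $s$, and $\|\tilde Gh\|_k\leq c\|h\|_{k-2}$; see \cite[\S3.2]{MP}.

For normal fields, let $G_1Y$ be the field $\Psi$ of (A3). Then
\begin{equation}
|G_1Y|_k\leq c\,\|Y\|_{k-2},\qquad \|G_1(Y')\|_{\calC^1}\leq c\,\|Y\|_\infty.
\label{eq:G1}
\end{equation}
The first bound follows from (A3) and the differential equation. For the second, solve $X''-X=Y$. Then $\|X'\|_{\calC^1}$ and $\|\frakJ X'-Y'\|_\infty$ are at most $c\|Y\|_\infty$. Subtract from $X'$ a smooth field of comparable size with the same values on $S$, and correct the remaining error by (A3).

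For a real function $h$ of $s$, with period $L/\rho$, define
\[
[h]=\frac{2\rho}{L}\int_0^{L/\rho}e^{-i\omega s}h\,ds,\qquad
N(h)=\sup_{0\leq s_0\leq L/\rho}\Big|\int_0^{s_0}e^{-i\omega s}h\,ds\Big|,
\]
and $Ph=h-\re\,([h]e^{i\omega s})$. Clearly
\begin{equation}
|[h]|\leq c\rho\,N(h),\qquad N(h)\leq c\rho^{-1}\|h\|_\infty.
\label{eq:N}
\end{equation}
By (A2) there is a unique $V=G_0h$ with $\calL V=Ph$ and $[V]=0$.

\begin{lemma}\label{le:G0}
The following estimates hold.
\begin{itemize}
\item[(i)] $\|G_0h\|_k\leq c\,(N(h)+\|h\|_{k-2})$. In particular, $G_0$ has norm $\calO(\rho^{-1})$.
\item[(ii)] If $h=\re\,(b(s)e^{im\omega s})$ with $m=0$ or $2$, then $N(h)\leq c\,(\|b\|_\infty+\rho^{-1}\|\dot b\|_\infty)$.
\item[(iii)] For any $V=\Pi_0V$, $N(Q(U,V))\leq c\,(\|V\|_2+\rho^{-1}\|\calL V\|_\infty)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V=G_0h$. By (A2), the eigenvalues of $\calL$ on the range of $P$ have modulus at least $\rho/c$. So the mean value of $\dot V^2+dV^2$ is at most $c\rho^{-2}\|h\|_\infty^2$. The square root of this function has Lipschitz constant at most $\|Ph\|_\infty$, whence
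\begin{equation}
\|V\|_\infty+\|\dot V\|_\infty\leq c\rho^{-1}\|h\|_\infty.
\label{eq:crude}
\end{equation}
Now solve $\ddot V_0+\omega^2V_0=Ph$ with $[V_0]=0$. The function $e^{-i\omega s}(\dot V_0+i\omega V_0)$ has mean zero and derivative $e^{-i\omega s}Ph$, so it is bounded by $cN(h)$. Since $V=V_0-\lambda G_0V_0$ and $\lambda=\calO(\rho)$, (\ref{eq:crude}) shows that $V$ and $\dot V$ are bounded by $cN(h)$. The differential equation then gives (i).

Part (ii) is an integration by parts. For (iii), put $\zeta=e^{-i\omega s}(\dot V+i\omega V)$. Then
\[
\dot V=\re\,(\zeta e^{i\omega s}),\qquad \omega V=\mathrm{Im}\,(\zeta e^{i\omega s}),\qquad |\dot\zeta|=|\calL V-\lambda V|.
\]
Thus $Q(U,V)$ is a sum of terms as in (ii), in which $b$ is a bounded constant multiple of $\zeta$.
\end{proof}

\subsection{The oscillating terms}

\begin{lemma}\label{le:A}
The operators
\[
A_0V=2\rho\,G_0Q(U,V),\qquad A_1\Psi=c_0\,G_1(\dot U\Psi')
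\]
are uniformly bounded for the norms $\|\cdot\|_k$ and $|\cdot|_k$ respectively, and their squares have norm $\calO(\rho)$. Hence $(1-A_0)^{-1}$ and $(1-A_1)^{-1}$ exist for small $\rho$. They are uniformly bounded, together with their derivatives in $a$.
\end{lemma}

\begin{proof}
Lemma~\ref{le:G0} gives
\[
\|A_0V\|_k\leq c\,(\rho\|V\|_k+\|\calL V\|_\infty),\qquad \|\calL A_0V\|_\infty\leq c\rho\|V\|_k.
\]
Since $\dot U\Psi'=\rho(U\Psi')'-\rho\,U\Psi''$, (\ref{eq:G1}) gives
\[
|A_1\Psi|_k\leq c\|\Psi'\|_{k-2}\leq c\,(\rho|\Psi|_k+\|\Psi\|_{\calC^1}),\qquad \|A_1\Psi\|_{\calC^1}\leq c\rho|\Psi|_k.
\]
In each case the two inequalities combine to bound the square. Finally, $(1-A_i)^{-1}=(1+A_i)(1-A_i^2)^{-1}$, and $A_i$ is real linear in $a$.
\end{proof}

\section{Filling the gaps}

\subsection{The amplitude equation}

We measure $\Xi=(V,W,\Psi)$ by $\|\Xi\|_k=\|V\|_k+\|W\|_k+|\Psi|_k$.

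\begin{proposition}\label{pr:red}
Fix an admissible family and $R>0$. For small $\rho$ and $|a|\leq R$ there are $\Xi$, $\beta\in\C$ and $p\in\calV$, smooth in $a$, such that the tube given by (\ref{eq:ansatz}) satisfies
\begin{equation}
\calH=\re\,(\beta e^{i\omega s})-\rho\langle p,\theta\rangle.
\label{eq:red}
\end{equation}
For each $k$, $\Xi$ and its derivatives in $a$ stay bounded in $\|\cdot\|_k$ as $\rho\to0$. Moreover, $p=\kappa+\calO(\rho^2)$ and
\begin{equation}
\rho^{-3}\beta=(\mu-\rho^{-2}\lambda)\,a+q\,|a|^2a+\calO(\rho).
\label{eq:beta}
\end{equation}
Here $q$ is given by (\ref{eq:q}), and $\mu\in\C$ is independent of $a$ and bounded independently of $R$. The error in (\ref{eq:beta}) is $\calO(\rho)$ together with its derivatives in $a$.
\end{proposition}

\begin{proof}
Apply the three projections to (\ref{eq:H}). We see that (\ref{eq:red}) holds for some $\beta$ and $p$ if
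\begin{equation}
\begin{split}
V&=(1-A_0)^{-1}G_0\Pi_0\big(Q(U,U)+f_2+\rho\,C(U)+\rho\,BU+\rho^2\calR\big),\\
W&=\tilde G\,\tilde\Pi\big(f_2+\rho\,(BU+f_3+E(U,W))+\rho^2\calR\big),\\
\Psi&=(1-A_1)^{-1}G_1\hat\Pi\big(BU+f_3+\rho\,\calR\big).
\end{split}
\label{eq:system}
\end{equation}
Here we have used $\kappa\in\calV$. By parts (i) and (ii) of Lemma~\ref{le:G0}, $G_0(Q(U,U)+\Pi_0f_2)$ is bounded. So (\ref{eq:system}) has the form
\[
\Xi=\Xi_0(a)+\rho\,\frakN(\Xi,a),
\]
where $\Xi_0$, $\frakN$ and all their derivatives are uniformly bounded on bounded sets, for each norm $\|\cdot\|_k$ with $k\geq2$.

For small $\rho$ the right side is a contraction of the unit ball about $\Xi_0(a)$. We define $\Xi$ to be the fixed point for $k=2$. By uniqueness it agrees with the fixed point for any other $k$ once $\rho$ is small enough. Differentiating the equation bounds its derivatives in $a$. The $\hat\Pi$ component of (\ref{eq:H}), together with (A3), gives $p=\kappa+\calO(\rho^2)$.

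It remains to compute $\beta=[\Pi_0\calH]$. We have $[V]=[Q(U,U)]=0$, and $[\Pi_0f_2]=\calO(\rho^\infty)$ because $f_2$ is smooth in $t$. Hence
\[
\beta=-\rho\lambda a+\rho^3\,[\,2Q(U,V)+C(U)+\Pi_0BU\,]+\calO(\rho^4).
\]
Since $\omega^2=d+\calO(\rho)$,
\[
Q(U,U)=\frac{d(2-d)}4\,|a|^2+\frac{d(2+d)}4\,\re\,(a^2e^{2i\omega s})+\calO(\rho).
\]
Set $V_*=d^{-1}\Pi_0f_2+V_2$, where
\[
V_2=\frac{2-d}4\,|a|^2-\frac{2+d}{12}\,\re\,(a^2e^{2i\omega s}).
\]
Both $\calL V$ and $\calL V_*$ equal $Q(U,U)+\Pi_0f_2+\calO(\rho)$, and $V-V_*$ is bounded. By Lemma~\ref{le:G0}(iii) and (\ref{eq:N}), $[Q(U,V-V_*)]=\calO(\rho)$. The same argument applies after differentiation in $a$. We may therefore replace $V$ by $V_*$.

The expression $2d^{-1}Q(U,\Pi_0f_2)+\Pi_0BU$ has the form $\re\,(b(t)\,a\,e^{i\omega s})$, with $b$ bounded in every $\calC^k$. It contributes $\mu a+\calO(\rho^\infty)$, where $\mu$ is the mean value of $b$. Finally,
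\begin{align*}
[2Q(U,V_2)]&=\frac d{12}\,(d^2-5d+10)\,|a|^2a+\calO(\rho),\\
[C(U)]&=-\frac d4\,(d+3)\,|a|^2a+\calO(\rho).
\end{align*}
The two coefficients add up to $d(d^2-8d+1)/12=q$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:1}}

Apply Proposition~\ref{pr:red} to $\Gamma$, with $\calV=0$, $S=\emptyset$ and $R=1$. Then $p=0$, and we need a very small zero of $\beta$.

\smallskip
\noindent{\bf Step 1: $\beta$ is almost equivariant.} Repeat the construction for the parametrization $\gamma(\cdot+\tau)$, identifying its normal bundle with that of $\gamma$ by parallel transport. Call the results $\Xi_\tau(a)$ and $\beta_\tau(a)$. The only change in (\ref{eq:system}) is that $f_2$, $f_3$, $\calR$ and the coefficients of $B$ and $\frakJ$ are evaluated at $t+\tau$. Thus $\Xi_0$ and $\frakN$ have bounded derivatives of all orders in $\tau$, and so do $\Xi_\tau$ and $\beta_\tau$.

On the other hand, uniqueness of the fixed point gives
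\begin{equation}
\Xi_\tau(a)=\Xi(ae^{-i\omega\tau/\rho})(\cdot+\tau),\qquad
\beta_\tau(a)=e^{i\omega\tau/\rho}\beta(ae^{-i\omega\tau/\rho}).
\label{eq:shift}
\end{equation}
For real $r$ with $|r|\leq1$, the $2\pi$-periodic function
\[
\psi\longmapsto e^{-i\psi}\beta(re^{i\psi})=\beta_{-\rho\psi/\omega}(r)
\]
therefore has $k$-th derivative $\calO(\rho^k)$ for every $k$. Let $b(r)$ be its mean value. It follows that there is a positive $\e=\calO(\rho^\infty)$ with
\begin{equation}
|\beta(re^{i\psi})-b(r)e^{i\psi}|\leq\e\qquad\mbox{for all }\psi\mbox{ and }|r|\leq1.
\label{eq:equiv}
\end{equation}

\noindent{\bf Step 2: a zero of $\beta$.} The function $b$ is odd, and (\ref{eq:beta}) gives $\del_r^3b=\rho^3(6q+\calO(\rho))$. By Taylor's formula,
\[
b(2r)-2b(r)=\rho^3r^3\,(6q+\calO(\rho)).
\]
The linear term, which may vanish at a resonance, has cancelled. Choose $r>0$ with $|q|\rho^3r^3=2\e$. Then one of $|b(r)|$ and $|b(2r)|$ is at least $2\e$. By (\ref{eq:equiv}), $\beta$ has winding number one on the corresponding circle. So $\beta(a)=0$ for some $a$ with $|a|\leq2r=\calO(\rho^\infty)$, and this solves (\ref{eq:cmc}).

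\smallskip
\noindent{\bf Step 3: the estimate.} By (\ref{eq:shift}) with $a=0$, all $t$-derivatives of $\Xi(0)$ are bounded in each $\|\cdot\|_k$. Hence $\Xi(0)$ is bounded in each $\calC^k$. For the value of $a$ just found, $U$ and $\Xi(a)-\Xi(0)$ are $\calO(\rho^\infty)$ in each $\|\cdot\|_k$, and so also in each $\calC^k$. This proves (\ref{eq:reg}). The hypersurface is smooth by elliptic regularity. It is embedded in $N\Gamma$, and hence in $M$ if $\Gamma$ is simple. \hfill $\Box$

\section{Degenerate geodesics}

We now let the curve vary in a finite dimensional family, and determine it, together with $a$, by a variational argument.

\subsection{Geodesic polygons}

Fix an integer $m\geq3$ such that $(\Lambda+1)/\sqrt m$ is less than the injectivity radius. For $z=(z_i)_{i\in\Z/m}\in M^m$ put
\[
l_i=\mathrm{dist}(z_i,z_{i+1}),\qquad \len(z)=\sum l_i,\qquad e(z)=\Big(m\sum l_i^2\Big)^{1/2}.
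\]
Let $\calP=\{e<\Lambda+1\}$. We regard $z\in\calP$ as the broken geodesic on $\R/\Z$ which passes through $z_i$ at time $i/m$. The sublevel sets of $e^2$ in $\calP$ are deformation retracts of those of the energy on the free loop space; see \cite[\S16]{Mi}, \cite{Kl}.

Let $v_i^-$ and $v_i^+$ be the incoming and outgoing velocities at $z_i$, and let $v_i=v_i^+-v_i^-$. Then $\nabla e=-v/e$ where $e>0$, so the critical points there are the closed geodesics.

For $\calU\subset\calP$ write $\calU^b=\calU\cap\{e<b\}$. Under either hypothesis of Theorem~\ref{th:2} there are an open set $\calU$ and $\eta_0>0$ with the following two properties.
\begin{itemize}
\item[(E1)] Within the slab $\{|e-\Lambda|<\eta_0\}$, the set $\calU$ is a union of gradient lines of $e$, and its frontier contains no critical point.
\item[(E2)] For all small $\eta>0$, inclusion induces a nonzero map
\[
H_*(\calU^{\Lambda+\eta},\calU^{\Lambda-4\eta})\longrightarrow H_*(\calU^{\Lambda+4\eta},\calU^{\Lambda-\eta}).
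\]
\end{itemize}
In case (i) take $\calU=\calP$. If the map in (E2) vanished, the class defining $\Lambda$ could be represented in $\calP^{\Lambda-\eta}$.

In case (ii) take for $\calU$ the union of the gradient lines in a thin slab which meet a small neighbourhood of the circle of parametrizations of $\Gamma$. This is the Gromoll--Meyer neighbourhood \cite{GM}, \cite[Ch.~I]{Ch}. Its closure contains no other critical points. Both groups in (E2) are the local homology of $\Gamma$, and the gradient flow shows that the map is an isomorphism.

Let $\calK$ be the set of critical points in $\calU$ at level $\Lambda$. It is compact by (E1).

\subsection{Rounding the corners}

Fix a smooth function $\chi$ which is $0$ near $(-\infty,-1]$ and $1$ near $[1,\infty)$, and let $0<\sigma<1/(2m)$. For $z$ near $\calK$, replace the polygon at the times $i/m+\tau$, $|\tau|\leq\sigma$, by
\begin{equation}
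\exp_{z_i}\big(\tau\,v_i^-+\tau\chi(\tau/\sigma)\,v_i\big).
\label{eq:round}
\end{equation}
This gives a smooth closed curve $\gamma_z$ of length $L(z)$, which we parametrize by arclength from $z_0$. Let $S$ consist of the points $t=iL/m$. We denote by $\delta\gamma$ the variation of $\gamma_z$ caused by a variation $\delta z$.

\begin{lemma}\label{le:round}
If $\sigma$ is small, the following hold for $z$ in a neighbourhood of $\calK$.
\begin{itemize}
\item[(i)] $|L-\len|\leq c\,\sigma|v|^2$ and $|\del_z(L-\len)|\leq c\,\sigma|v|$, with $c$ independent of $\sigma$.
\item[(ii)] There is an injective linear map $\calB_z$ from $\bigoplus_i(v_i^-)^\perp$ to the smooth normal fields along $\gamma_z$, depending smoothly on $z$, whose range $\calV_z$ satisfies (A3).
\item[(iii)] If $\delta z=\xi\in\bigoplus_i(v_i^-)^\perp$, then $\int\langle\calB_z\xi,\delta\gamma\rangle\,dt\geq|\xi|^2/(2\Lambda)$.
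\end{itemize}
\end{lemma}

\begin{proof}
Use normal coordinates at $z_i$ and the variable $\tau/\sigma$. The change of length at this vertex is then $\sigma$ times a function of $(\sigma,z_i,v_i^-,v_i)$ which is smooth up to $\sigma=0$. The old and new arcs have the same endpoints, and they coincide with a geodesic when $v_i=0$. So this function vanishes to second order at $v_i=0$, which gives (i).

Let $v_i^\perp$ be the part of $v_i$ orthogonal to $v_i^-$. The curvature vector of (\ref{eq:round}), written in normal coordinates, vanishes when $v_i^\perp=0$. Average its derivative with respect to $v_i$ over the segment from $v_i-v_i^\perp$ to $v_i$, project the result to $N\gamma_z$, and sum over $i$. This defines $\calB_z$, and $\kappa=\calB_zv^\perp\in\calV_z$.

The remaining assertions are open conditions, so we may check them for $z\in\calK$. There
\[
\calB_z\xi=\frakJ\big(\chi(\tau/\sigma)J_i\big)\quad\mbox{near }z_i,
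\]
where $J_i$ is the Jacobi field with $J_i=0$ and $J_i'=\xi_i/\Lambda$ at $z_i$. The map
\[
(\Psi,\xi)\longmapsto(\frakJ\Psi-\calB_z\xi,\ \Psi|_S)
\]
is Fredholm of index zero. If $(\Psi,\xi)$ is in its kernel, then
\[
\Psi-\sum_i\big(\chi(\tau/\sigma)-{\bf 1}_{\tau>0}\big)J_i
\]
is a broken Jacobi field vanishing at the vertices. It is zero, since the edges contain no conjugate points. The jumps of its derivative are $\xi_i/\Lambda$, so $\xi=0$ and $\Psi=0$. The map is thus an isomorphism, which proves (ii).

Near $z_i$, the field $\calB_z\xi$ has integral $\xi_i/\Lambda+\calO(\sigma|\xi|)$ in a parallel frame. Its $L^1$ norm is $\calO(|\xi|)$ uniformly in $\sigma$, and on its support the normal part of $\delta\gamma$ is $\xi_i+\calO(\sigma|\xi|)$. This gives (iii).
\end{proof}

\subsection{The reduced energy}

We shall fix four constants $\sigma$, $K$, $K'$, $R_0$, in this order, and then take $\rho$ small. Put $\eta=K'\rho^2$ and
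\[
\Omega=\{z\in\calU:\ |e-\Lambda|<4\eta\},\qquad Z=\{z\in\Omega:\ |v|<3K\rho\}.
\]
By compactness, $Z$ lies in any given neighbourhood of $\calK$ when $\rho$ is small.

Set $y_i=ml_i/e-1$. Then $\sum(1+y_i)^2=m$, that is, $2\sum y_i=-|y|^2$. Hence, near $\calK$,
\begin{equation}
e-\len=\frac e{2m}\,|y|^2,\qquad |y|^2\leq c\sum(y_{i-1}-y_i)^2\leq c\,|v|^2.
\label{eq:y}
\end{equation}
On $Z$ we therefore have $L=\Lambda+\calO(\rho^2)$, and $\kappa=\calB_zv^\perp=\calO(\rho)$. Let $j$ be an integer nearest to $\sqrt d\,\Lambda/(2\pi\rho)$. The curves $\gamma_z$, $z\in Z$, then form an admissible family with this one value of $j$.

Apply Proposition~\ref{pr:red} for $|a|\leq2R_0$. For the resulting tube define
\[
\calE(z,a)=\frac{n}{|S^d|\,\rho^d}\Big(\mathrm{Area}-\frac d\rho\,\mathrm{Vol}\Big),
\]
where the enclosed volume is measured in $N\gamma_z$. Below, $|p|$ means $\|p\|_\infty$.

\begin{lemma}\label{le:E}
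The function $\calE$ is smooth, and for unit variations $\delta z$ and $\delta a$,
\begin{align}
\del_z\calE\cdot\delta z&=-\int\langle p,\delta\gamma\rangle\,dt+\calO(\rho|p|+|\beta|),\label{eq:Ez}\\
\rho^{-1}\del_a\calE\cdot\delta a&=\frac{nL}2\,\re\,(\beta\,\overline{\delta a})+\calO(\rho|p|+\rho|\beta|).\label{eq:Ea}
\end{align}
Moreover $\del_z(\calE-L)=\calO(\rho^2)$. For small $\rho$ we have $|\calE-L|\leq c\rho^2$, where $c$ depends only on $(M,g)$ and $\Lambda$.
\end{lemma}

\begin{proof}
Near a given $z$, identify the curves by proportional arclength, and their normal bundles by a smooth family of isometries. Then $U$ is independent of $z$, and (\ref{eq:system}) depends smoothly on $z$. The operators $\del_s$, $\calL$, $\tilde G$, $G_1$ and the functions $f_2$, $f_3$ have bounded $z$-derivatives. Differentiating the factors $\kappa/\rho$ in $B$ and $\calR$ costs a factor $\rho^{-1}$. So does differentiating $G_0$, because $\del_zG_0=-G_0(\del_z\calL)G_0$. Consequently $\Xi$ is smooth in $z$, and $\|\del_z\Xi\|_2=\calO(\rho^{-1})$.

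The unit normal of the tube is $\theta+\calO(\rho)$. For a variation with normal velocity $\varphi$, the first variation formula reads
\begin{equation}
\delta\calE=\frac n{|S^d|\,\rho}\int\calH\,\varphi\,(1+\calO(\rho))\,dt\,d\theta.
\label{eq:first}
\end{equation}
The normal velocities caused by $\delta z$ and $\delta a$ are, respectively,
\[
\langle\delta\gamma,\theta\rangle+\calO(\rho),\qquad
\rho^2\big(\re\,(\delta a\,e^{i\omega s})+\langle\del_a\Psi\cdot\delta a,\theta\rangle+\calO(\rho)\big).
\]
Insert these and (\ref{eq:red}) in (\ref{eq:first}). The mean values of $\theta_i$ and $\theta_i\theta_k$ on $S^d$ are $0$ and $\delta_{ik}/n$, so we obtain (\ref{eq:Ez}) and (\ref{eq:Ea}). Since $p=\kappa+\calO(\rho^2)$ and $\beta=\calO(\rho^2)$, (\ref{eq:Ez}) gives $\del_z(\calE-L)=\calO(\rho^2)$.

By (\ref{eq:fermi}), the value of $\calE$ on the geodesic tube about $\gamma_z$ is $L+\calO(\rho^2)$. The constant here depends only on $(M,g)$ and $\Lambda$, because $\kappa\to0$ smoothly. Along the segment from $(0,0)$ to $(w,\Phi)$, both $\calH$ and $\varphi$ are $\calO(\rho^2)$. By (\ref{eq:first}), $\calE$ changes along it by only $\calO(\rho^3)$.
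\end{proof}

Fix a cutoff function $\vartheta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $z\in\Omega$ define
\[
F(z,a)=e(z)+\vartheta\Big(\frac{|v|}{K\rho}\Big)\big(\calE(z,a)-\len(z)\big).
\]
Where $K\rho\leq|v|\leq2K\rho$, Lemmas~\ref{le:round} and~\ref{le:E} give
\[
|\del_z(F-e)|\leq c\,(\sigma K+K^{-1})\,\rho+\calO(\rho^2),\qquad |\del_ze|\geq K\rho/c,
\]
with $c$ independent of the four constants. We fix $\sigma$ small and $K$ large, so that
\begin{equation}
\del_zF\neq0\quad\mbox{wherever }|v|\geq K\rho.
\label{eq:nocrit}
\end{equation}
Since $|F-e|\leq c\,(1+\sigma K^2)\rho^2$, we can next fix $K'$ so that
\begin{equation}
|F-e|<\eta.
\label{eq:close}
\end{equation}

Put $\lambda_0=d-(2\pi j\rho/\Lambda)^2$. On $Z$ we have $|\mu|+\rho^{-2}|\lambda-\lambda_0|+1\leq c_1$, with $c_1$ independent of $R_0$. Define $R_0$ by $3|q|R_0^2=4c_1$. For at least one $R\in\{R_0,2R_0\}$, the real number $b=qR^2-\rho^{-2}\lambda_0$ then satisfies $|b|\geq2c_1$. With this $R$, (\ref{eq:beta}) gives
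\begin{equation}
|\rho^{-3}\beta-b\,a|\leq\tfrac12\,|b\,a|\qquad\mbox{for }z\in Z,\ |a|=R.
\label{eq:bdry}
\end{equation}
Let $D=\{|a|\leq R\}$.

\begin{lemma}\label{le:crit}
Let $(z,a)\in\Omega\times D$ satisfy $\del_zF=0$. If also $\del_aF=0$, then $\beta=0$ and $p=0$. If $|a|=R$, then $\del_aF\cdot a$ is nonzero and has the sign of $b$.
\end{lemma}

\begin{proof}
By (\ref{eq:nocrit}), $F=\calE+(e-\len)$ near $(z,a)$. With $T_i=v_i^-/|v_i^-|$, we have
\[
\del_z(e-\len)\cdot\delta z=\sum y_i\,\delta l_i=\sum(y_{i-1}-y_i)\langle T_i,\delta z_i\rangle+\calO(\rho|y||\delta z|).
\]
First take $\delta z_i=(y_{i-1}-y_i)T_i$. At a point of $\calK$, a variation in the directions $T_i$ only slides the vertices along the geodesic. So the normal part of $\delta\gamma$ is $o(|\delta z|)$ as $\rho\to0$. From (\ref{eq:y}) and (\ref{eq:Ez}) we get
\[
|y|\leq o(1)\,|p|+c\,|\beta|.
\]
Next write $p=\calB_z\xi$ and take $\delta z=\xi$. Lemma~\ref{le:round}(iii) gives
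\[
|p|\leq c\,(\rho|y|+\rho|p|+|\beta|).
\]
Hence $|p|\leq c|\beta|$, and the error in (\ref{eq:Ea}) is $\calO(\rho|\beta|)$. The first assertion follows, and the second follows from (\ref{eq:bdry}).
\end{proof}

\subsection{Proof of Theorem~\ref{th:2} and Corollary~\ref{co:1}}

By Lemma~\ref{le:crit}, a critical point of $F$ in $\Omega\times D$ gives a solution of (\ref{eq:cmc}). The required estimates then come from Proposition~\ref{pr:red}, and the curves converge as stated because $Z$ shrinks to $\calK$. Suppose, for contradiction, that $F$ has no critical point.

There is then a smooth vector field $X$ on $\Omega\times D$ with $XF=-1$, which points strictly inward along $\Omega\times\del D$ if $b>0$, and strictly outward if $b<0$. Indeed, at a boundary point with $\del_zF\neq0$, the component of $X$ along $D$ can be chosen freely. At a boundary point with $\del_zF=0$, Lemma~\ref{le:crit} provides a suitable vector. These local choices can be patched by a partition of unity.

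Outside a small neighbourhood of $\calK$ we have $F=e$, and there we take the component of $X$ along $\calP$ to be $-\nabla e/|\nabla e|^2$. By (E1), the flow of $X$ cannot cross the frontier of $\calU$.

Let $D'=\emptyset$ if $b>0$, and $D'=\del D$ if $b<0$. Move each point of $\calU^{\Lambda+\eta}\times D$ along $X$ until $F\leq\Lambda-2\eta$ or $a\in D'$. Points with $e\leq\Lambda-3\eta$ stay fixed. The stopping time is continuous by transversality. By (\ref{eq:close}), moving points remain in $\{|e-\Lambda|<3\eta\}$, and every point ends with $e<\Lambda-\eta$ or $a\in D'$. Thus the inclusion
\[
(\calU^{\Lambda+\eta},\calU^{\Lambda-4\eta})\times(D,D')\longrightarrow(\calU^{\Lambda+4\eta},\calU^{\Lambda-\eta})\times(D,D')
\]
is zero in homology. But taking the product with $(D,D')$ only shifts homology, naturally, by $0$ or $2$ degrees. This contradicts (E2) and proves Theorem~\ref{th:2}.

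A min-max length always exists, by the Lyusternik--Fet argument \cite{Kl}. This gives the first assertion of the corollary. If $M$ is not simply connected, let $\Lambda$ be the least length of a noncontractible loop, and let $\calU$ be the set of noncontractible polygons. Then (E1) holds, and (E2) holds in degree zero. Every geodesic in $\calK$ is simple, since otherwise it would split into two shorter loops, one of them noncontractible. As $\calK$ is compact, the tubes are embedded for small $\rho$. \hfill $\Box$

\section{Submanifolds of higher dimension}

In this section we prove Theorem~\ref{th:3}. Now $\ell\geq2$ and $d=n-\ell\geq1$. We first construct a metric whose geodesic tubes are CMC and have simple resonances. We then perturb it by a term vanishing to infinite order along $\Gamma$.

\subsection{A model metric}

Let $h$ be the round metric on $S^\ell$. Let $X_i$ be the standard Killing fields generating the group $SO(\ell)$ of rotations about the poles. Define metrics $h_r$ on $S^\ell$, and a function $f=\calO(r^4)$, by
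\[
h_r^{-1}=h^{-1}+r^4\sum X_i\otimes X_i,\qquad (e^{f})^d\,\mathrm{vol}_{h_r}=\mathrm{vol}_h.
\]
On $S^\ell\times B^{d+1}$, with polar coordinates $x=r\theta$ in the ball, set
\[
g_0=dr^2+e^{r^2/\ell}\,h_r+r^2e^{2f}g_{S^d}.
\]
This metric is smooth, since $f$ is a smooth function of $r^4$ and of the point of $S^\ell$. It equals $|dx|^2+e^{r^2/\ell}h+\calO(r^4)$. Hence $\Gamma=\{x=0\}$ is totally geodesic, and its Jacobi operator $\Delta_h-1$ is invertible.

The tube of radius $r$ has area element $J(r)\,\mathrm{vol}_h\,d\theta$, where $J=r^de^{r^2/2}$. So it satisfies $nH=\hh(r)$, with
\[
\hh=J'/J=d/r+r.
\]
Primes now denote $r$-derivatives, and all norms and integrals refer to the fixed product metric on $S^\ell\times S^d$. The linearization of $nH$ at this tube is the self-adjoint operator
\begin{equation}
\calA_r=-e^{-r^2/\ell}\Big(\Delta_h+r^4\sum X_i^2\Big)-r^{-2}e^{-2f}\Delta_\theta+\hh'(r).
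\label{eq:Ar}
\end{equation}

For large even $l$, let $r_l\sim\sqrt d/l$ solve
\begin{equation}
e^{-r^2/\ell}\,l(l+\ell-1)=-\hh'(r).
\label{eq:res}
\end{equation}
Let $\phi_l$ be the zonal harmonic of degree $l$ on $S^\ell$, normalized in $L^2$. Let $\calQ(u)$ be the quadratic term in the expansion of $nH$ for the graph $r=r_l+u$. In what follows, $C$ denotes exponents which depend only on $\ell$ and $d$.

\begin{lemma}\label{le:model}
Write $r=r_l$ and $\phi=\phi_l$. For large even $l$, the kernel of $\calA_r$ is spanned by $\phi$, and
\[
\|v\|_{H^2}\leq r^{-C}\|\calA_rv\|_{L^2}\quad\mbox{for }v\perp\phi,\qquad\quad
\Big|\int\phi\,\calQ(\phi)\Big|\geq r^C.
\]
\end{lemma}

\begin{proof}
The operator $\calA_r$ preserves the functions with mean zero on each fibre. On these, $\calA_r\geq1-\calO(r^2)$. On functions which are constant on fibres its eigenvalues are
\[
e^{-r^2/\ell}\big(k(k+\ell-1)-l(l+\ell-1)+r^4\,m(m+\ell-2)\big),\qquad 0\leq m\leq k,
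\]
and $m=0$ occurs only for zonal harmonics. Except when $(k,m)=(l,0)$, these have modulus at least $r^4/2$. After dilating $S^\ell$ by $1/r$, the operator $r^2\calA_r$ is uniformly elliptic with uniformly smooth coefficients. This gives the first estimate.

For the second, consider $\mathrm{Area}-\hh(r)\mathrm{Vol}$ on the graph of $a\phi$, $a\in\R$. Since $X_i\phi=0$, it equals
\[
\int\Big(J(r+a\phi)\sqrt{1+a^2e^{-(r+a\phi)^2/\ell}|\nabla\phi|_h^2}-\hh(r)\int_0^{r+a\phi}J\Big).
\]
By the first variation formula, the coefficient of $a^3$ is $\frac13J\int\phi\,\calQ(\phi)$. By direct expansion, it is
\[
\frac16\,(J'''-\hh J'')\int\phi^3+\frac12\,(Je^{-r^2/\ell})'\int\phi\,|\nabla\phi|_h^2.
\]
Now $J'''-\hh J''=J(\hh''+2\hh\hh')$ and $2\int\phi|\nabla\phi|_h^2=l(l+\ell-1)\int\phi^3$. Using (\ref{eq:res}), we find
\begin{align*}
4\int\phi\,\calQ(\phi)&=\Big(2\hh''+\hh\hh'+\frac{6r}{\ell}\,\hh'\Big)\int\phi^3\\
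&=\Big(\frac{d(4-d)}{r^3}-\frac{6d}{\ell r}+\calO(r)\Big)\int\phi^3.
\end{align*}
The factor in parentheses has modulus at least $1$ for small $r$, including when $d=4$.

It remains to bound $\int\phi^3$ from below. Write $l=2p$ and $\nu=(\ell-1)/2>0$. Then $\phi$ is a multiple of the Gegenbauer polynomial $C_l^\nu$ in the height function. By Dougall's linearization formula \cite[Theorem~6.8.2]{AAR}, the coefficient of $C_l^\nu$ in the expansion of $(C_l^\nu)^2$ is
\[
\frac{2p+\nu}{3p+\nu}\,\Big(\frac{(\nu)_p}{p!}\Big)^3\,\frac{(2\nu)_{3p}}{(\nu)_{3p}}\,\frac{(2p)!}{(2\nu)_{2p}},
\]
where $(\nu)_p$ is the rising factorial. This is comparable to $p^{2\nu-2}$. Since $|C_l^\nu|\leq C_l^\nu(1)=(2\nu)_l/l!$ grows at most polynomially, $|\int\phi^3|\geq r^C$.
\end{proof}

\subsection{Opening the gaps}

Restrict $l$ to the large powers of $2$. Put $\e_l=\pm e^{-l}$, with the sign of $\int\phi_l\calQ(\phi_l)$. Define $g$ by the same formula as $g_0$, but with $f$ replaced by
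\[
f+\frac1d\sum_l\e_l\,(r-r_l)\,\vartheta\big(20\,|r/r_l-1|\big)\,\phi_l,
\]
where $\vartheta$ is the cutoff function of \S5.3. The summands have disjoint supports, and their sum is smooth and vanishes to infinite order along $\Gamma$. So $\Gamma$ is still totally geodesic and nondegenerate. We extend $g$ from a neighbourhood of $\Gamma$ to $S^\ell\times S^{d+1}$ in any way. The tube of radius $r_l$ now has
\[
nH=\hh(r_l)+\e_l\phi_l.
\]

\begin{proposition}\label{pr:none}
There is $N$ such that, for large $l$, no graph $r=r_l+u$ with $\|u\|_{\calC^2}\leq r_l^N$ satisfies $nH=\hh(r_l)$ in the metric $g$.
\end{proposition}

\begin{proof}
We drop the index $l$, and write $|j^2u|=|u|+|\nabla u|+|\nabla^2u|$. Such a graph would satisfy
\begin{equation}
0=\e\phi+\calA_ru+\calQ(u)+\calO\big(r^{-C}(|j^2u|^3+|\e|\,|j^2u|)\big),
\label{eq:graph}
\end{equation}
where the coefficients of $\calQ$ are $\calO(r^{-C})$. Write $u=a\phi+v$ with $v\perp\phi$. Project (\ref{eq:graph}) off $\phi$ and use Lemma~\ref{le:model}. This gives $\|v\|_{H^2}\leq r^{N-C}\|u\|_{H^2}$. If $N$ is large it follows, after increasing $C$, that
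\[
\|v\|_{H^2}\leq r^{N-C}|a|.
\]
Now integrate (\ref{eq:graph}) against $\phi$, and use the lemma again:
\[
0=\e\,\big(1+\calO(r^{N-C})\big)+a^2\,\big(1+\calO(r^{N-C})\big)\int\phi\,\calQ(\phi).
\]
For $N>C$ this is impossible, by the choice of the sign of $\e$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{th:3}:} Take the radii $\rho=d/\hh(r_l)$. Suppose that, along a subsequence, (\ref{eq:cmc}) has solutions $(w,\Phi)$ satisfying (\ref{eq:reg}). The tube of radius $r_l$ is $\calT_\rho(w_*,0)$, where $w_*=r_l/\rho-1=\calO(\rho^2)$. With $\calH=n\rho H-d$, we have $\calH(w,\Phi)=0$ and $\calH(w_*,0)=\calO(\rho^\infty)$.

As in the proof of Proposition~\ref{pr:H}, $\calH$ is a smooth function of $\rho$ and of the ordinary $2$-jets of $w$ and $\Phi$. Its linearization at $(0,0)$ is $\rho\,\calA_\rho(\rho w+\langle\Phi,\theta\rangle)$, up to $\calO(\rho^\infty)$. Subtracting the two equations, and using (\ref{eq:Ar}) and (\ref{eq:reg}), we get
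\[
(\Delta_\theta+d)(w-w_*)+\rho\,\langle(\Delta_h-1)\Phi,\theta\rangle=\rho^2\,{\mathcal D}(w-w_*,\Phi)+\calO(\rho^\infty).
\]
Here ${\mathcal D}$ is a linear operator of second order whose coefficients are bounded in every $\calC^k$.

The two terms on the left lie in the kernel and the range of $\hat\Pi$ respectively, and $\Delta_\theta+d$ is invertible on the kernel. So the numbers $m_k=\|w-w_*\|_{H^k}+\|\Phi\|_{H^k}$ satisfy
\[
m_k\leq c_k\,\rho\,m_{k+2}+\calO(\rho^\infty).
\]
Each $m_k$ is bounded, and iteration gives $m_k=\calO(\rho^\infty)$ for all $k$. Thus $\calT_\rho(w,\Phi)$ is a graph $r=r_l+u$ with $\|u\|_{\calC^2}=\calO(\rho^\infty)$. This contradicts Proposition~\ref{pr:none}. \hfill $\Box$

\end{document}
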